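# Singular Radon transforms and maximal functions along flat curves in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove $L^p$ estimates for maximal functions and singular Radon transforms along variable curves in $\mathbb R^n$ which may be flat to infinite order. As a consequence, the theorem of Carbery, Vance, Wainger and Watson on convex curves extends to every Lie group. For curves depending analytically on the base point and on finitely many non-oscillating Hölder functions of the parameter, the maximal operator is always bounded, and we determine exactly when the singular Radon transform is bounded.

## 1. Introduction

We develop a diffeomorphism invariant $L^p$ theory, in any dimension, for averages along variable curves whose curvature may vanish to infinite order. In the plane a theory of this kind is due to Seeger and Wainger [15].

Let $\Omega\Subset\Omega_0$ be bounded open sets in $\mathbb R^n$. Consider absolutely continuous curves $t\mapsto\Gamma(x,t)$, $|t|\le c_0$, with $\Gamma(x,0)=x$, such that each $\Gamma_t=\Gamma(\cdot,t)$ is a diffeomorphism between neighborhoods of $\overline\Omega_0$. Define vector fields $W_t$ by
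$$t\,\dot\Gamma(x,t)=W_t(\Gamma(x,t)).\tag{1.1}$$
For small $\varepsilon>0$ we study
$$\mathcal Mf(x)=\sup_{0<r<\varepsilon}\frac1r\int_0^r|f(\Gamma_tx)|\,dt,\qquad \mathcal Rf(x)=\text{p.v.}\int_{-\varepsilon}^{\varepsilon}f(\Gamma_tx)\,\frac{dt}t.\tag{1.2}$$

We state our three hypotheses for $t>0$. Write
$$W_t=\sum_{i=1}^qw_i(\cdot,t)\,Y_i=w(\cdot,t)\cdot Y,\tag{1.3}$$
where $Y_1,\dots,Y_q$ are smooth vector fields on $\overline\Omega_0$ and $w$ is Borel measurable and smooth in $x$. The $Y_i$ need not be independent or satisfy Hörmander's condition.

**Doubling Hypothesis (D.H.).** *There are $\delta>0$ and invertible $q\times q$ matrices $D(x,r)$, Borel in $r$ and smooth in $x\in\overline\Omega_0$, such that for all $m$ and $0<s\le r\le c_0$*
$$\|D(\cdot,r)^{-1}D(\cdot,s)\|_{C^m}\le C_m(s/r)^\delta,\qquad \|D(\cdot,r)^{-1}w(\cdot,r)\|_{C^m}\le C_m.\tag{1.4}$$

No bound is imposed on $D(x,r)^{-1}D(x,2r)$. This is what allows flat curves.

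**Convexity Hypothesis (C.H.).** *For $x\in\Omega_0$, $r\le c_0/2$ and unit vectors $\zeta$, the function $\varphi(t)=\langle\zeta,D(x,r)^{-1}w(x,t)\rangle$ satisfies*
$$\operatorname{Var}_{[r/2,r]}\varphi\le C,\tag{1.5}$$
$$|\{t\in[r,2r]:|\varphi(t)|\le\kappa\}|\le C\kappa^\delta r,\qquad\kappa>0.\tag{1.6}$$

Put $Z_i^r=\sum_lD_{li}(\cdot,r)Y_l$. For $I=(i_1,\dots,i_k)$ put $|I|=k$ and $Z_I^r=[Z^r_{i_1},[\dots,Z^r_{i_k}]]$.

**Finiteness Hypothesis (F.H.).** *There is $N$ such that for $|I|=N+1$, $x\in\Omega_0$, $r\le c_0$ and all covectors $\xi$*
$$|\langle\xi,Z_I^r(x)\rangle|\le C\sum_{|I'|\le N}|\langle\xi,Z^r_{I'}(x)\rangle|.$$

For the singular integral the two halves of the curve must be compared. Let
$$|\xi|^\pm_{x,r}=\sup\big\{|\langle\xi,[W_{t_1},[\dots,W_{t_k}]](x)\rangle|:\ 1\le k\le N,\ 0<\pm t_i\le r\big\}.$$
We call $\Gamma$ *balanced* if there is $A\ge1$ such that, for all $x,\xi$ and all small $t>0$,
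$$|\langle\xi,W_{t}(x)\rangle|\le A\,|\xi|^-_{x,At},\qquad |\langle\xi,W_{-t}(x)\rangle|\le A\,|\xi|^+_{x,At}.\tag{1.7}$$

**Theorem A.** *Assume (D.H.), (C.H.) and (F.H.), and let $\varepsilon$ be small.*

*(i) $\mathcal M$ is bounded from $L^p$ to $L^p(\Omega)$ for $1<p\le\infty$. So is the maximal operator of the family $\Gamma_t^{-1}$.*

*(ii) Suppose either that $\Gamma_{-t}=\Gamma_t^{-1}$, or that $\Gamma$ is balanced and $\Gamma(x,-t)$ also satisfies the three hypotheses, all with the same $N$. Then $\mathcal R$ is bounded from $L^p$ to $L^p(\Omega)$ for $1<p<\infty$.*

All these conditions are invariant under a change of variables in $x$: one pushes forward the $Y_i$ and treats $w$ and $D$ as functions.

Families of finite type were treated by Christ, Nagel, Stein and Wainger [7], and real analytic families by Stein and Street [17]. The translation invariant flat theory goes back to [13] and has two branches. One assumes doubling of the slope and permits polygonal curves [5], [20]; the theorem of [15] belongs here. The other assumes an infinitesimal doubling condition and uses families of dilations [1], [2], [3]; our matrices $D$ are modeled on these. For $n\ge3$, the earlier results on non-commuting flat families known to us concern the Heisenberg group. They are due to Carbery, Wainger and Wright [4], Kim [11] and Zhang [19], and the last paper proposes an extension to other stratified groups.

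Theorem A extends the second branch. Condition (1.6) excludes polygons, so it does not contain the theorem of [15]. Nor do we claim to cover every smooth family of finite type.

**Convex curves and analytic vector fields.** Let $\gamma=(\gamma_1,\dots,\gamma_q)$ be a continuous odd curve, of class $C^q$ for $t>0$, with $\gamma_1(t)=t$. Let $\mathcal D_k$ and $\mathcal N_k$ be the Wronskians of $(\dot\gamma_1,\dots,\dot\gamma_k)$ and $(\gamma_1,\dots,\gamma_k)$. Put $\mathcal D_0=1$ and $h_k=\mathcal N_k/\mathcal D_{k-1}$. The conditions of [2] are
$$\mathcal D_k(t)>0,\qquad t\,\dot h_k(t)\ge c\,h_k(t)>0\qquad(t>0,\ 1\le k\le q).\tag{1.8}$$

**Theorem B.** *Let $\gamma$ satisfy (1.8), let $Y_1,\dots,Y_q$ be any real analytic vector fields, and define $\Gamma$ by $\dot\Gamma=\sum\dot\gamma_i(t)Y_i(\Gamma)$, $\Gamma(x,0)=x$. Then, locally in $x$, both halves of $\Gamma$ satisfy the three hypotheses and $\Gamma$ is balanced. Hence $\mathcal M$ and $\mathcal R$ are bounded from $L^p$ to $L^p(\Omega)$ for $1<p<\infty$.*

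For example, let $g(t)$ be a curve in a Lie group $G$ with $g(-t)=g(t)^{-1}$ and $g(0)=e$. Suppose that its development $\int_0^tg^{-1}\dot g$, $t>0$, satisfies (1.8) in some basis of its linear span. Theorems A and B and left invariance show that the operators (1.2) along $xg(t)$ and $xg(t)^{-1}$ are bounded on $L^p(G)$, with left Haar measure. On the Heisenberg group this is the main theorem of [19] with four of its conditions removed.

**Non-oscillating families.** Call a function *non-oscillating* if it is definable in an o-minimal expansion of $\mathbb R_{\rm an}$, the real field with restricted analytic functions; see [8]. All functions built from these by algebraic operations, $\exp$ and $\log$ qualify, such as $e^{-1/t^2}$ or $t/\log(1/|t|)$.

**Theorem C.** *Let $\Gamma(x,t)=\Phi(x,\gamma(t))$, where $\Phi$ is real analytic near $(x_0,0)\in\mathbb R^n\times\mathbb R^m$ and $\Phi(x,0)=x$. Let $\gamma$ be non-oscillating with $\gamma(t)=O(|t|^\beta)$ for some $\beta>0$.*

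*(i) For small $\varepsilon$ and a small neighborhood $\Omega$ of $x_0$, $\mathcal M$ is bounded from $L^p$ to $L^p(\Omega)$ for all $p>1$.*

*(ii) If $\Gamma$ is balanced near $x_0$ for some $N$, the same holds for $\mathcal R$ and all $1<p<\infty$. Conversely, if $\mathcal R$ is bounded from $L^p$ to $L^p(\Omega)$ for one such $p$ and one neighborhood $\Omega$ of $x_0$, then $\Gamma$ is balanced near $x_0$ for some $N$.*

*Remarks.* (a) The theorem covers $\exp(\sum\gamma_i(t)Y_i)x$ for arbitrary analytic $Y_i$. If $\gamma$ is odd then $\Gamma_{-t}=\Gamma_t^{-1}$, and the proof shows that $\mathcal R$ is bounded.

(b) Part (i) extends to the surfaces $\Phi(x,t,\gamma(|t|))$, $t\in\mathbb R^k$. Use polar coordinates and regard the angle as an additional space variable which is left fixed.

(c) The bound $O(|t|^\beta)$ cannot be omitted. For the curve $(t,1/\log(1/t))$ and the characteristic function $f$ of $[-1,1]\times[-\kappa,\kappa]$, one has $\mathcal Mf\ge1/2$ on a strip of width $\kappa^{1/2}$.

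In §2 we obtain a Littlewood–Paley decomposition from Rota's martingale construction [14], in the spirit of [16]. It requires no comparison between the volumes of balls at neighboring scales. In §3 Theorem A is reduced to an $L^2$ smoothing lemma, which is proved in §4. In §5 we verify the hypotheses for Theorems B and C, and in §6 we prove that balance is necessary.

## 2. Preliminary reductions and Littlewood–Paley decompositions

Functions are real valued, and $\|\cdot\|$ denotes the norm or operator norm in $L^2$. Constants depend only on the data in the hypotheses and on $p$.

Fix $\chi_0,\chi_1,\chi\in C_0^\infty(\Omega_0)$ with values in $[0,1]$, such that $\chi_0=1$ on $\Omega$, $\chi_1=1$ near $\operatorname{supp}\chi_0$, and $\chi=1$ near $\operatorname{supp}\chi_1$. We replace $Y_i$ by $\chi Y_i$. For small $\varepsilon$ and $x\in\operatorname{supp}\chi_0$, the curves $\Gamma_tx$ and $\Gamma_t^{-1}x$ are unchanged and stay in $\{\chi_1=1\}$. By induction on $|I|$, the new brackets are expressed through the old ones as
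$$\chi^{|I|}Z_I^r+\sum_{|I'|<|I|}b_{I,I'}\,\chi^{|I'|}Z^r_{I'},$$
with uniformly smooth coefficients. This triangular system can be inverted, so (F.H.) persists. We now regard $\Omega_0$ as a subset of a flat torus $\mathbb T$, on which all flows are globally defined.

In §§2–4 we put $t=\varepsilon e^\tau$, $\tau\le1$, and index $\Gamma,W,w,D,Z$ by $\tau$. Let $T_\tau f=f\circ\Gamma_\tau$, so that $\partial_\tau T_\tau=T_\tau W_\tau$. By (1.4) the $C^m$ norms of $W_\tau$ and $Z_i^\tau$ are $O(e^{\delta\tau})$. Hence $\Gamma_\tau$ is $O(e^{\delta\tau})$-close to the identity in $C^1$. We write $e^{sV}$ for composition with the flow of $V$.

For $0<h\le1$ define
$$\nabla_{b,h}f=(h^{|I|}Z_I^bf)_{1\le|I|\le N},\qquad\|f\|_{b,h}=\|\nabla_{b,h}f\|.$$
Call a vector field *$b$-controlled* if it equals $v\cdot Z^b$ with $v$ uniformly bounded in each $C^m$. For $a\le b$, the fields $e^{\delta(b-a)}W_a$ and $e^{\delta(b-a)}Z_i^a$ are $b$-controlled.

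**Lemma 2.1.** *Let $V$ and $V_l=v_l\cdot Z^b$ be $b$-controlled. The following hold pointwise.*

*(i) For $k\le N$,*
$$h^k[V_1,[\dots,V_k]]f=h^k\sum_{|I|=k}v_{1,i_1}\cdots v_{k,i_k}Z_I^bf+O(h|\nabla_{b,h}f|).$$
*For $k=N+1$ the left side is $O(h|\nabla_{b,h}f|)$.*

*(ii) $|\nabla_{a,h}f|\lesssim e^{-\delta(b-a)}|\nabla_{b,h}f|$ for $a\le b$.*

*(iii) $|\nabla_{b,h}e^{sV}f|\lesssim e^{sV}|\nabla_{b,h}f|$ for $|s|\le h$, and $|\nabla_{b,1}T_bf|\lesssim T_b|\nabla_{b,1}f|$.*

*Proof.* In (i), any term in which a coefficient is differentiated contains a bracket of length less than $k$. For $k=N+1$ apply (F.H.) to the main term. Part (ii) follows from (i).

For (iii), transport a covector along the flow of $V$, obtaining $(x_s,\xi_s)$. Put $p_I(s)=h^{|I|}\langle\xi_s,Z_I^b(x_s)\rangle$. Then $\dot p_I=h^{|I|}\langle\xi_s,[V,Z_I^b](x_s)\rangle$, so $|\dot p|\lesssim h^{-1}|p|$ by (i). Thus $|p(0)|\approx|p(s)|$ for $|s|\le h$. Taking $\xi_s=df(x_s)$ gives the first assertion. Along the flow $\Gamma_s$, $s\le b$, and with $h=1$, we have $|\dot p|\lesssim e^{-\delta(b-s)}|p|$, which gives the second. ∎

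We use some standard facts about Dirichlet forms [10]. Let $\mathcal E(f)=\int\|V_\alpha f\|^2d\mu(\alpha)$ on $C^\infty(\mathbb T)$, where the $V_\alpha$ are vector fields with $\int\|V_\alpha\|_{C^1}^2d\mu<\infty$. Then $\mathcal E$ is closable. If $\mathcal L\ge0$ is the operator associated with its closure, we call $R=(I+\mathcal L)^{-1}$ the *resolvent* of $\mathcal E$. It is a self-adjoint Markov operator with $0\le R\le I$, and a larger form has a smaller resolvent. By the spectral theorem,
$$\mathcal E(Rf)\le\|f\|^2,\qquad\mathcal E(Rf)\le\mathcal E(f),\qquad\|f-Rf\|^2\le\mathcal E(f).\tag{2.1}$$
Inequalities proved for smooth functions will be extended to form domains by approximation.

For $j\ge0$ let $R_j$ be the resolvent of
$$\mathcal E_j(f)=\int_{-\infty}^{-j}e^{-\delta(j+\tau)}\|\chi_1W_\tau f\|^2d\tau.$$
In the balanced case we add to $\mathcal E_j$ the corresponding expression for $\Gamma(x,-t)$. Then
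$$\mathcal E_{j+1}\le e^{-\delta}\mathcal E_j,\qquad\mathcal E_i(f)\lesssim e^{-2\delta(i-j)}\|f\|_{-j-1,1}^2\quad(i\ge j+C).\tag{2.2}$$
In the balanced case the second inequality holds with the norm belonging to either half of the curve. Indeed, by (1.7) and Lemma 2.1, $|\chi_1W_\tau f|\lesssim e^{-\delta(b-\tau)}|\nabla_{b,1}f|$ for $b\ge\tau+\log A$, whichever halves $W$ and $\nabla$ come from.

Fix a large integer $L$ and put
$$P_i=R_L\cdots R_{i+1}R_i\,R_iR_{i+1}\cdots R_L\quad(0\le i\le L),\qquad P_{-1}=0,\quad P_{L+1}=I.$$
Let $\Delta_i=P_{i+1}-P_i$ for $-1\le i\le L$, and $\Delta_i=0$ otherwise. Since $R_i^2\le I$, the $\Delta_i$ are positive semidefinite. Their sum is $I$, so
$$\sum_i\|\Delta_i^{1/2}f\|^2=\|f\|^2.\tag{2.3}$$

**Lemma 2.2.** *For $1<p<\infty$, uniformly in $L$,*
$$\big\|\sup_i|P_if|\big\|_p+\Big\|\Big(\sum_i|\Delta_if|^2\Big)^{1/2}\Big\|_p\lesssim\|f\|_p.$$

*Proof.* This is Rota's argument. Let $x_{L+1},x_L,\dots,x_0$ be the Markov chain in which $x_{L+1}$ is uniformly distributed and the step from $x_{i+1}$ to $x_i$ is given by $R_i$. By self-adjointness,
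$$F_i:=\mathbb E[f(x_{L+1})\mid x_0,\dots,x_i]=(R_i\cdots R_Lf)(x_i),\qquad\mathbb E[F_i\mid x_{L+1}]=P_if(x_{L+1}).$$
Apply the inequalities of Doob and Burkholder to the martingale $(F_i)$, and then condition on $x_{L+1}$. ∎

## 3. $L^p$-boundedness of the maximal function and the singular integral

For $j\ge0$ let $\mathcal A_j=\int_{-j-1}^{-j}T_\tau\,d\tau$. The main estimate is the following; its proof occupies §4.

**Lemma 3.1.** *Let $\|f\|\le1$ and $0<\rho\le1$. Each of $\mathcal A_jf$ and $\mathcal A_j^*f$ lies within $L^2$ distance $C\rho^c$ of a smooth function $g$ with $\|g\|_{-j-1,1}\le C\rho^{-1}$.*

Consider positivity preserving operators $A_j$, $j\ge0$, uniformly bounded on $L^1$ and $L^\infty$. We call the sequence *adapted* if both $(A_j)$ and $(A_j^*)$ satisfy
$$\|(I-R_i)A_j\|\lesssim e^{-c(i-j)},\qquad i\ge j,\tag{3.1}$$
$$\|(A_j-\chi_0)f\|\lesssim\mathcal E_j(f)^{1/2}+e^{-\delta j}\|f\|.\tag{3.2}$$

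The sequence $A_j=\chi_0\mathcal A_j$ is adapted. Indeed, multiplication by $\chi_0$ preserves the conclusion of Lemma 3.1. So by (2.1) and (2.2) the norm in (3.1), for $A_j$ or $A_j^*$, is $O(\rho^c+e^{-\delta(i-j)}\rho^{-1})$, and we take $\rho=e^{-\delta(i-j)/2}$. Inequality (3.2) follows by the Cauchy–Schwarz inequality from
$$\chi_0(T_\tau f-f)=\int_{-\infty}^\tau\chi_0T_s(\chi_1W_sf)\,ds.$$
For the adjoint we use in addition $T_\tau^*\chi_0-\chi_0=T_\tau^{-1}\chi_0(I-T_\tau)+O(e^{\delta\tau})$.

**Proposition 3.2.** *Let $(A_j)$ and $(A_j')$ be adapted, and let $1<p<\infty$. Then, uniformly in $L$,*
$$\big\|\sup_{j\le L}|A_jf|\big\|_p\lesssim\|f\|_p,\qquad\Big\|\sum_{j\le L}(A_j-A_j')f\Big\|_p\lesssim\|f\|_p.$$

*Proof.* Put $B_{j,i}=A_j$ for $i\ge j$, and $B_{j,i}=A_j-\chi_0$ for $i<j$. We claim that
$$\|B_{j,i}\Delta_i^{1/2}\|+\|\Delta_i^{1/2}B_{j,i}\|\lesssim e^{-c|i-j|}.\tag{3.3}$$
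We have $\|B\Delta^{1/2}\|^2\le\|B\Delta\|\,\|B\|$, and the assumptions are symmetric under adjoints. So it suffices to estimate $B_{j,i}\Delta_i$.

For $i\ge j$, telescoping the product $P_i$ gives
$$\|A_j(I-P_i)\|\le2\sum_{l\ge i}\|A_j(I-R_l)\|\lesssim e^{-c(i-j)}.$$
Now let $0\le i\le j$ and $\|f\|\le1$. Put $g_l=R_l\cdots R_i(R_i\cdots R_Lf)$ for $i\le l\le L$, so that $g_L=P_if$. By (2.1), (2.2) and induction,
$$\mathcal E_l(g_l)\le e^{-\delta(l-i)},\qquad\|g_{l+1}-g_l\|^2\le\mathcal E_{l+1}(g_l)\le e^{-\delta(l-i)}.$$
Thus $\|P_if-g_j\|\lesssim e^{-\delta(j-i)/2}$. Applying (3.2) to $g_j$ gives $\|(A_j-\chi_0)P_i\|\lesssim e^{-\delta(j-i)/2}$. This proves (3.3).

Since $A_j-\chi_0P_j=\sum_iB_{j,i}\Delta_i$, we have
$$\sup_j|A_jf|\le\sup_j|P_jf|+\sum_{k\in\mathbb Z}\mathcal G_kf,\qquad\mathcal G_kf=\Big(\sum_j|B_{j,j+k}\Delta_{j+k}f|^2\Big)^{1/2}.$$
By (3.3) and (2.3), $\|\mathcal G_kf\|\lesssim e^{-c|k|}\|f\|$. This gives the maximal inequality for $p=2$, and hence for $p\ge2$.

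For $p<2$ we use the bootstrap of [12], [9]. Suppose the maximal inequality holds for some $p_0\le2$. By positivity, the map $(f_j)\mapsto(A_jf_j)$ is bounded on $L^{p_0}(\ell^\infty)$. It is also bounded on every $L^s(\ell^s)$. Interpolation gives
$$\Big\|\Big(\sum|A_jf_j|^2\Big)^{1/2}\Big\|_p\lesssim\Big\|\Big(\sum|f_j|^2\Big)^{1/2}\Big\|_p,\qquad\frac12\le\frac1p<\frac12+\frac1{2p_0}.\tag{3.4}$$
By Lemma 2.2 the $\mathcal G_k$ are uniformly bounded in this range. Interpolation with the $L^2$ estimate makes their norms summable, so the maximal inequality holds in the same range. Iterating, we obtain it and (3.4) for all $1<p\le2$.

Finally, $A_j-A_j'=B_{j,i}-B_{j,i}'$ for every $i$. Write
$$\sum_j(A_j-A_j')=\sum_{k,l}H_{k,l},\qquad H_{k,l}=\sum_j\Delta_{j+l}(A_j-A_j')\Delta_{j+k}.$$
By (3.3) and (2.3), $\|H_{k,l}\|\lesssim e^{-c\max(|k|,|l|)}$. By Lemma 2.2, its dual, and (3.4), the $H_{k,l}$ are uniformly bounded on $L^p$ for $1<p\le2$. We interpolate and sum. For $p>2$ we pass to adjoints. ∎

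*Proof of Theorem A.* On $\Omega$ we have $\mathcal Mf\lesssim\sup_jA_j|f|$, with $A_j=\chi_0\mathcal A_j$. The corresponding averages for $\Gamma_t^{-1}$ differ from $A_j^*$ by operators of norm $O(e^{-\delta j})$ on every $L^p$. This gives (i).

For smooth $f$ we have $\mathcal Rf=\sum_j(A_j-A_j')f$ on $\Omega$, where $A_j'$ belongs to the family $\Gamma(x,-t)$. In the balanced case both sequences are adapted. If $\Gamma_{-t}=\Gamma_t^{-1}$, we replace $A_j'$ by $A_j^*$ with a summable error. In either case Proposition 3.2 gives (ii). ∎

## 4. Proof of Lemma 3.1

We first work on one short interval. Let $0<h\le\eta\le1/8$, $J=[a,a+\eta]\subset(-\infty,0]$, and $b=a+2\eta$. The symbol $\mathbb E$ now denotes the average over $\tau\in J$, or over $\boldsymbol\tau=(\tau_1,\dots,\tau_q)\in J^q$. Put $u(x,\tau)=D(x,b)^{-1}w(x,\tau)$, so that $W_\tau=u(\cdot,\tau)\cdot Z^b$.

Fix an even function $\psi\ge0$ in $C_0^\infty(-1,1)$ with integral $1$, and let
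$$S_\tau=\int\psi(\sigma)\,e^{\sigma hW_\tau}d\sigma.$$
Since $\psi$ is even, $\|S_\tau^*-S_\tau\|\lesssim h$.

**Lemma 4.1.** $\ \|\mathbb E\,T_\tau f\|\lesssim\mathbb E\|S_\tau f\|+(h/\eta)^{1/2}(\|f\|+\|f\|_{b,h})$.

*Proof.* Replacing $T_\tau$ by $\int\psi(\sigma)T_{\tau+\sigma h}\,d\sigma$ changes the average by $O(h/\eta)$ in operator norm. For $|s|\le h$,
$$T_{\tau+s}f-T_\tau e^{sW_\tau}f=\int_0^sT_{\tau+s'}(W_{\tau+s'}-W_\tau)\,e^{(s-s')W_\tau}f\,ds'.$$
To estimate the integrand, apply Lemma 2.1(iii) and change variables along the flow of $W_\tau$. This flow moves points by $O(h)$, and $u$ is Lipschitz in $x$. So the square of the norm of the integrand is at most a constant times
$$h^{-2}\int\big(|u(y,\tau+s')-u(y,\tau)|^2+h^2\big)\,|\nabla_{b,h}f(y)|^2dy.$$
By (1.5) and the boundedness of $u$, we have $\mathbb E|u(y,\tau+s')-u(y,\tau)|^2\lesssim h/\eta$ for each $y$. The lemma follows. ∎

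Next we iterate the $TT^*$ method, an idea taken from [6], [7], [3]. We arrange that the same $q$ parameters recur periodically. Let $d$ be a large integer and $\nu=4qd$. Let $(i_1,\dots,i_\nu)$ consist of $d$ repetitions of the block $(1,1,\dots,q,q,q,q,\dots,1,1)$, and put
$$G_{\boldsymbol\tau}=S_{\tau_{i_1}}\cdots S_{\tau_{i_\nu}},\qquad G=\mathbb E\,G_{\boldsymbol\tau}.$$
Let $H=\mathbb E\,S_\tau^*S_\tau$ and $K_{\boldsymbol\tau}=S_{\tau_q}^*S_{\tau_q}\cdots S_{\tau_1}^*S_{\tau_1}$, so that $\mathbb EK_{\boldsymbol\tau}=H^q$. For $\|f\|\le1$, Jensen's inequality and the spectral theorem give
$$(\mathbb E\|S_\tau f\|)^{2q}\le\langle H^qf,f\rangle\le\mathbb E\|K_{\boldsymbol\tau}f\|,\qquad(\mathbb E\|K_{\boldsymbol\tau}f\|)^{2d}\le\mathbb E\langle(K_{\boldsymbol\tau}^*K_{\boldsymbol\tau})^df,f\rangle.$$
Hence
$$(\mathbb E\|S_\tau f\|)^\nu\le\langle Gf,f\rangle+O(h),\qquad\|f\|\le1.\tag{4.1}$$

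**Lemma 4.2.** *There are $d$ and $M$, depending only on $q,N,\delta$, such that for $h\le\eta^M$*
$$\|Gf\|_{a,h}\lesssim\eta^{-M}\|f\|+\eta^2\|f\|_{b,h}.$$

*Proof. Step 1: a universal identity.* Let $\mathfrak f$ be the free nilpotent Lie algebra of step $N$ with generators $e_1,\dots,e_q$ and iterated brackets $e_I$. The right-trivialized partial derivatives of $\sigma\mapsto\prod_{l\le\nu}\exp(\sigma_le_{i_l})$ are the polynomials
$$v_l(\sigma)=e^{\sigma_1\operatorname{ad}e_{i_1}}\cdots e^{\sigma_{l-1}\operatorname{ad}e_{i_{l-1}}}e_{i_l}.$$
The subgroups $\exp(\mathbb Re_i)$ generate the group, so some finite product of them has positive measure. For large $d$ this product is contained in the image of our map. By Sard's theorem the $v_l(\sigma)$ span $\mathfrak f$ for some $\sigma$. Cramer's rule now gives polynomials $P\not\equiv0$ and $c_{I,l}$ such that
$$P(\sigma)\,e_I=\sum_lc_{I,l}(\sigma)\,v_l(\sigma),\qquad|I|\le N.\tag{4.2}$$

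*Step 2: integration by parts.* Fix $\boldsymbol\tau$ and put $V_i=hW_{\tau_i}$. Identify $\mathfrak f$ with the elements of degree at most $N$ in the free Lie algebra. Let $\pi$ be the restriction to $\mathfrak f$ of the homomorphism $e_i\mapsto V_i$.

For $v\in\mathfrak f$, the field $\pi([e_i,v])-[V_i,\pi(v)]$ is a combination of brackets of the $V_l$ of length $N+1$. Differentiate $e^{(s-s')V_i}\pi(e^{s'\operatorname{ad}e_i}v)e^{s'V_i}$ in $s'$ and use Lemma 2.1. For $|s|\le1$ this gives
$$\|e^{sV_i}\pi(v)f-\pi(e^{s\operatorname{ad}e_i}v)e^{sV_i}f\|\lesssim h|v|\,\|f\|_{b,h}.$$
Let $U_\sigma=e^{\sigma_1V_{i_1}}\cdots e^{\sigma_\nu V_{i_\nu}}$, $\sigma\in[-1,1]^\nu$. Moving $V_{i_l}$ to the left, we find $\partial_{\sigma_l}U_\sigma f=\pi(v_l(\sigma))U_\sigma f+O(h\|f\|_{b,h})$ in $L^2$. By (4.2),
$$P(\sigma)\,\pi(e_I)U_\sigma f=\sum_lc_{I,l}(\sigma)\,\partial_{\sigma_l}U_\sigma f+O(h\|f\|_{b,h}).$$

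We have $G_{\boldsymbol\tau}=\int U_\sigma\prod\psi(\sigma_l)\,d\sigma$. For $0<\theta<1$ insert
$$1=\frac{P^2}{P^2+\theta^2}+\frac{\theta^2}{P^2+\theta^2}.$$
In the first term use the preceding identity and integrate by parts. The integral of the second fraction is $O(\theta^{c})$, by the sublevel set estimate for a nonzero polynomial. Therefore
$$\|\pi(e_I)G_{\boldsymbol\tau}f\|\lesssim\theta^{-2}\|f\|+(h/\theta+\theta^{c})\|f\|_{b,h}.\tag{4.3}$$

*Step 3: return to the fields $Z^a$.* Let $x\in\Omega_0$ and $0<\kappa<1$. Call $\boldsymbol\tau$ *good for $x$* if each of the $q$ vectors $D(x,a)^{-1}w(x,\tau_i)$ has distance more than $\kappa$ from the span of the others. Apply (1.6) in each variable, with $\zeta$ orthogonal to the other vectors. It shows that the remaining $\boldsymbol\tau$ have relative measure $O(\kappa^\delta/\eta)$ in $J^q$.

If $\boldsymbol\tau$ is good for $x$, the columns of $D(x,b)^{-1}D(x,a)$ are combinations of the $u(x,\tau_i)$ with coefficients at most $1/\kappa$. Apply Lemma 2.1(i) to the brackets of the $Z_i^a$ and to those of the $W_{\tau_i}$, and compare the main terms at $x$. For every smooth $g$ we get
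$$|\nabla_{a,h}g(x)|\lesssim\kappa^{-N}\Big(\sum_{|I|\le N}|\pi(e_I)g(x)|+h|\nabla_{b,h}g(x)|\Big).$$
For the other $\boldsymbol\tau$ we use $|\nabla_{a,h}g|\lesssim|\nabla_{b,h}g|$ and the Cauchy–Schwarz inequality in $\boldsymbol\tau$. Take $g=G_{\boldsymbol\tau}f$, for which $\|g\|_{b,h}\lesssim\|f\|_{b,h}$. With (4.3) we obtain
$$\|Gf\|_{a,h}\lesssim\kappa^{-N}\theta^{-2}\|f\|+\Big(\kappa^{-N}(h/\theta+\theta^c)+(\kappa^\delta/\eta)^{1/2}\Big)\|f\|_{b,h}.$$
Choose $\kappa=\eta^{5/\delta}$, then $\theta^c=\eta^2\kappa^N$, and finally $M$ large. ∎

*Proof of Lemma 3.1.* For flat curves the two seminorms in Lemma 4.2 are not comparable. We shall use monotonicity to show that, for a given function at a given frequency, this matters on few of the intervals $J$.

For $k\ge3$ put $\eta=2^{-k}$, $\lambda=\eta^{-M-1}$ and $h=\eta^{2M+6}$. Let $Q_\tau^k$ be the resolvent of
$$\mathcal F_\tau^k(f)=\lambda^{-2}\int_{-\infty}^\tau\|f\|_{s,h}^2\,ds.$$
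These forms increase with $\tau$, and $\mathcal F_\tau^{k+1}\le\mathcal F_\tau^k\lesssim\mathcal F_\tau^{k+1}$. By Lemma 2.1(ii),
$$\mathcal F_\tau^k(f)\lesssim\lambda^{-2}\|f\|_{\tau,h}^2\lesssim\eta^{-1}\mathcal F^k_{\tau+\eta}(f).\tag{4.4}$$
Let $\Pi_\tau^k=Q_\tau^{k+1}-Q_\tau^k$. Then $0\le\Pi_\tau^k\le I$, and (2.1) and (4.4) give
$$\|\Pi^k_{\tau+\eta}f\|_{\tau,h}\lesssim\lambda\eta^{-1/2}\|f\|,\qquad\|\Pi_\tau^kf\|\lesssim\lambda^{-1}\|f\|_{\tau,h}.\tag{4.5}$$

Let $\|f\|\le1$, and let $\tau',\tau''$ be measurable functions of $\tau$ with values in $[\tau-3\eta,\tau+3\eta]$. The operators $Q_\tau^k$ decrease with $\tau$, and $X^2\le X$ whenever $0\le X\le I$. Therefore
$$\int_{-j-1}^{-j}\|(Q^k_{\tau'}-Q^k_{\tau''})f\|^2d\tau\le\int_{-j-1}^{-j}\langle(Q^k_{\tau-3\eta}-Q^k_{\tau+3\eta})f,f\rangle\,d\tau\le6\eta.\tag{4.6}$$
The same holds for $Q^{k+1}$, and hence, up to a constant, for $\Pi^k$.

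Divide $[-j-1,-j]$ into intervals $J=[a,a+\eta]$. Put $f_J=\Pi^k_{a+3\eta}f$ and $\epsilon_J=\|f_J-\Pi_a^kf\|$. By (4.6),
$$\sum_J\eta\,\epsilon_J\lesssim\eta^{1/2},\qquad\int_{-j-1}^{-j}T_\tau\Pi_\tau^kf\,d\tau=\sum_J\int_JT_\tau f_J\,d\tau+O(\eta^{1/2}).$$
By (4.5) we have $\|f_J\|_{b,h}\lesssim\lambda\eta^{-1/2}$. Lemma 4.2 and the second inequality in (4.5) then give
$$|\langle Gf_J,f_J\rangle|\lesssim\epsilon_J+\|\Pi_a^kGf_J\|\lesssim\epsilon_J+\lambda^{-1}\|Gf_J\|_{a,h}\lesssim\epsilon_J+\eta.$$
The error term of Lemma 4.1 for $f_J$ is $O(\eta)$. By (4.1) it follows that $\|\int_JT_\tau f_J\,d\tau\|\lesssim\eta(\epsilon_J+\eta)^{1/\nu}$. Summing over $J$ with Jensen's inequality,
$$\Big\|\int_{-j-1}^{-j}T_\tau\Pi_\tau^k\,d\tau\Big\|\lesssim2^{-k/(2\nu)}.$$

By (2.1), $Q_\tau^k\to I$ strongly as $k\to\infty$. Summing the last estimate over all indices from $k$ on, and using (4.6) once more, we arrive at
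$$\Big\|\mathcal A_j-\int_{-j-1}^{-j}T_\tau Q^k_{\tau+\eta}\,d\tau\Big\|\lesssim2^{-k/(2\nu)}.\tag{4.7}$$
By (2.1) and (4.4), $\|Q^k_{\tau+\eta}f\|_{\tau,1}\lesssim h^{-N}\lambda\eta^{-1/2}=2^{Ck}$. By Lemma 2.1(ii) and (iii), both $T_\tau Q^k_{\tau+\eta}f$ and $Q^k_{\tau+\eta}T_\tau^*f$ therefore lie in the $L^2$ closure of
$$\{g\in C^\infty:\|g\|_{-j-1,1}\le C2^{Ck}\}.$$
This closure is convex, so it also contains their integrals in $\tau$. Choose $k$ with $2^{Ck}\approx\rho^{-1}$ and apply (4.7) and its adjoint. ∎

## 5. Convex curves and non-oscillating families

In both applications $D$ solves a differential system of the kind used in [2].

**Lemma 5.1.** *Let $D(t)$ be an invertible complex matrix with $C^1$ columns $v_1,\dots,v_q$. Put $v_{q+1}=0$, and suppose*
$$\dot v_k=\omega_k(v_k+v_{k+1}),\tag{5.1}$$
*where the $\omega_k$ are continuous, $\operatorname{Re}\omega_k\ge\frac34|\omega_k|$ and $t|\omega_k|\ge4\delta$. Then $\|D(r)^{-1}D(s)\|\lesssim(s/r)^\delta$ for $s\le r$.*

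*If the data are real, then (1.5) and (1.6), the latter with exponent $1/q$, hold for $w=v_1$. If moreover $\omega_1=1/t$, they also hold for $w=t\dot v_1$. The constants depend only on $q$ and $\delta$.*

*Proof.* For a unit vector $\zeta$ put $y_k(t)=\langle\zeta,D(r)^{-1}v_k(t)\rangle$ and $m(t)=\max_k2^k|y_k(t)|$. Then $m(r)\approx1$. At an index where the maximum is attained we have $|y_{k+1}|\le|y_k|/2$, so $\frac d{dt}|y_k|\ge|\omega_k||y_k|/4$. Thus $t^{-\delta}m(t)$ increases, which is the first assertion.

Now let the data be real, and put $d_k=y_k+y_{k+1}$. Then
$$\dot y_k=\omega_kd_k,\qquad\dot d_k-\omega_kd_k=\dot y_{k+1}.\tag{5.2}$$
Hence $d_k\exp(-\int\omega_k)$ is monotone wherever $\dot y_{k+1}$ has constant sign. By downward induction, $(0,c_0]$ splits into at most $2^q$ intervals on which no $\dot y_k$ changes sign.

We claim that every interval $J\subset[r,2r]$ of length $\theta r$ satisfies
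$$\mu:=\int_J|\dot y_1|\,dt\gtrsim\theta^q.\tag{5.3}$$
We may assume that no $\dot y_k$ changes sign on $J$. Let $J_1=J$, and let $J_{k+1}$ be the middle third of $J_k$. Suppose $\int_{J_k}|\dot y_k|\lesssim\mu\theta^{1-k}$. Since $\omega_k\gtrsim1/r$, the mean of $|d_k|$ over $J_k$ is $O(\mu\theta^{-k})$. Choose a point in each outer third of $J_k$ at which $|d_k|\lesssim\mu\theta^{-k}$. Integrating (5.2) between these points gives $\int_{J_{k+1}}|\dot y_{k+1}|\lesssim\mu\theta^{-k}$. By induction, the mean of $\sum|d_k|$ over $J_q$ is $O(\mu\theta^{-q})$. But $\sum|d_k|\approx m(t)\gtrsim1$ there, and (5.3) follows.

For $w=v_1$ we have $\varphi=y_1$, which is piecewise monotone with boundedly many pieces. For $w=t\dot v_1$ we have $\varphi=d_1$, and $\varphi/t=\dot y_1$ is piecewise monotone in the same sense. In both cases $\varphi$ is bounded on $(0,r]$, so (1.5) holds. Also, the set in (1.6) is covered by boundedly many intervals on each of which $\int|\dot y_1|\le2\kappa$. Thus (5.3) gives (1.6). ∎

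We obtain (F.H.) from a Noetherian argument, as in [17]. Let $F_1,\dots,F_q$ be vector fields in $x$, analytic in $(x,\alpha)$ near $(x_0,0)$. The ring of analytic germs in $(x,\alpha)$ is Noetherian. So the following holds for all large $N$.

(5.4) *Every iterated bracket of the $F_i$ is, near $(x_0,0)$, a combination with analytic coefficients of the brackets of length at most $N$.*

In particular (F.H.) holds near $x_0$, for small $c_0$, whenever $Z_i^r=F_i(\cdot,\alpha(r))$ with $\alpha(r)\to0$.

*Proof of Theorem B.* Since $\mathcal D_{k-1}\ne0$, there is a unique vector
$$v_k\in(-1)^{k-1}\gamma+\operatorname{span}(\dot\gamma,\dots,\gamma^{(k-1)})$$
whose first $k-1$ coordinates vanish. Its $k$th coordinate is $h_k$, and $v_{q+1}=0$.

Both $\dot v_k$ and $v_k+v_{k+1}$ lie in $\operatorname{span}(\dot\gamma,\dots,\gamma^{(k)})$, and a vector in this span is determined by its first $k$ coordinates. Hence (5.1) holds with $\omega_k=\dot h_k/h_k$. Moreover $\omega_1=1/t$ and $w=t\dot\gamma=t\dot v_1=v_1+v_2$. Lemma 5.1 gives (D.H.) and (C.H.). We get (F.H.) from (5.4), taking the entries of $D(r)$ as the parameters $\alpha$. Finally $W_{-t}=-W_t$, so the other half satisfies the hypotheses and $\Gamma$ is balanced. ∎

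**Preparation of non-oscillating families.** Let $\Gamma$ be as in Theorem C, with $x_0=0$. The germs at $0+$ of definable functions form a Hardy field $\mathcal H$ [8]. Thus $\mathcal H$ is a field closed under differentiation, and each element has a finite or infinite limit. L'Hôpital's rule may therefore be used in both directions. In particular, if $0\ne e\in\mathcal H$ and $e=O(t^\beta)$, then
$$t\dot e=O(t^\beta),\qquad\lim_{t\to0+}t\dot e/e\ge\beta.\tag{5.5}$$

From now on $\alpha(t)$ denotes a finite tuple of elements of $\mathcal H$ tending to $0$, which we enlarge when needed. Analytic functions of $\alpha(t)$ belong to $\mathcal H$. A finite sum $\sum g_l(t)F_l(x,\alpha(t))$, with $g_l\in\mathcal H$ and $F_l$ analytic, can be written as $g(t)F(x,\alpha(t))$, where $g$ is the largest $g_l$ in modulus. Indeed each $g_l/g$ is a constant plus a germ tending to $0$.

For $0\ne e\in\mathcal H$, write $f\sim e$ if $f(x,t)=e(t)U(x,\alpha(t))$ with $U$ analytic and $U(x,0)\equiv1$. Then $f/e\to1$ uniformly in a complex neighborhood of $x=0$. This relation respects products and quotients. Moreover
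$$f\sim e\ \text{ and }\ e\to0\quad\Longrightarrow\quad\dot f\sim\dot e.\tag{5.6}$$
To see this, write $\dot f=\dot e\,\big(U+\sum_l(e\dot\alpha_l/\dot e)\,\partial_{\alpha_l}U\big)$. By l'Hôpital's rule, $e\dot\alpha_l/\dot e$ has the same limit as $\alpha_l/\log|e|$, which is $0$.

**Lemma 5.2.** *For small $x$ and $t>0$, (1.3) holds with analytic $Y_i$ and $w_i\sim e_i$, where $e_1=O(t^\beta)$ and $e_{i+1}=o(e_i)$.*

*Proof.* If $W_t\equiv0$, take $q=1$, $Y_1=0$ and $w_1=t$. In general $W_t=\sum t\dot\gamma_l(t)F_l(x,\gamma(t))$ with analytic $F_l$. So by (5.5), $W_t=g(t)F(x,\alpha(t))$ with $g=O(t^\beta)$. Suppose inductively that
$$W_t=\sum_{i\le k}w_iY_i+g(t)F(x,\alpha(t)),$$
where the $w_i$ are as required and, if $k\ge1$, $g=o(e_k)$.

Let $\mathfrak M$ be the module generated by $Y_1,\dots,Y_k$ over the ring $\mathbb R\{x\}$ of analytic germs. Consider the linear functionals $\Lambda$ on $\mathbb R\{x\}^n$ which annihilate $\mathfrak M$ and involve finitely many Taylor coefficients. The germs $\Lambda(F(\cdot,\alpha))$ generate an ideal in $\mathbb R\{\alpha\}$. Choose finitely many generators $r_l(\alpha)=\Lambda_l(F(\cdot,\alpha))$.

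Modulo any power of the ideal $(x_1,\dots,x_n)$, linear algebra shows that $F$ lies in the submodule of $\mathbb R\{x,\alpha\}^n$ generated by the $Y_i$ and the $r_l\partial_{x_j}$. Krull's intersection theorem then gives
$$F=\sum_{i\le k}q_iY_i+\sum_lr_lG_l$$
with analytic $q_i$ and $G_l$. We absorb $gq_i$ into $w_i$, which preserves $w_i\sim e_i$.

If all the germs $g(t)r_l(\alpha(t))$ vanish, we are done. Otherwise let $e_{k+1}=g\,r_l(\alpha)$ be the largest in modulus. The remainder has the form $e_{k+1}G(x,\alpha(t))$, and $\Lambda_l(G(\cdot,\alpha(t)))=1$. Put $Y_{k+1}=G(\cdot,0)$ and $w_{k+1}=e_{k+1}$. The new remainder has the required form. Also $\Lambda_l(Y_{k+1})=1$, so $Y_{k+1}\notin\mathfrak M$. Since $\mathbb R\{x\}^n$ is Noetherian, the process stops. ∎

*Proof of the boundedness assertions in Theorem C.* Put $v_1=w$. Given $v_k$, let $h_k$ be its $k$th coordinate, and define
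$$\omega_k=\dot h_k/h_k,\qquad v_{k+1}=\omega_k^{-1}\dot v_k-v_k=\frac{h_k}{\omega_k}\,\partial_t\Big(\frac{v_k}{h_k}\Big).$$
We claim that the first $k-1$ coordinates of $v_k$ vanish, and that the others satisfy $v_{k,i}\sim e_{k,i}$ with $e_{k,i}=O(t^\beta)$ and $e_{k,i+1}=o(e_{k,i})$. This follows by induction. The second formula for $v_{k+1}$, together with (5.6) and l'Hôpital's rule, gives the relation $\sim$ and the ordering. The first formula, applied to the $e_{k,i}$, gives the bound $O(t^\beta)$ by (5.5).

Thus $D=(v_1,\dots,v_q)$ is triangular and invertible, $v_{q+1}=0$, and $\omega_k\sim\dot e_{k,k}/e_{k,k}$. By (5.5), Lemma 5.1 applies uniformly for small $t$ and small complex $x$. Cauchy's estimates give the first part of (1.4). The second part holds because $D^{-1}w=(1,0,\dots,0)$. For real $x$ the lemma gives (C.H.).

The $Z_i^r$ have the form $F_i(\cdot,\alpha(r))$, so (5.4) gives (F.H.) for every large $N$. The same reasoning applies to $\Gamma(x,-t)$. Theorem A now gives the result. ∎

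## 6. Necessity of the balance condition

Let $\Gamma$ be as in Theorem C, and suppose $\mathcal R$ is bounded from $L^p$ to $L^p(\Omega)$. We may decrease $\varepsilon$, since this changes $\mathcal R$ by a bounded operator. By symmetry it suffices to find $N$ such that, for $x$ near $x_0$ and $0<s<r\le\varepsilon/2$,
$$\langle\xi,W_s(x)\rangle=1\ge|\xi|^-_{x,2r}\quad\Longrightarrow\quad\log(r/s)\lesssim1.\tag{6.1}$$
We shall test $\mathcal R$ on a bump function adapted to the negative half of the curve at scale $r$.

**Generators for the negative half.** Apply Lemma 5.2 to $\Gamma(x,-t)$. For $t_1<\dots<t_q$ we have
$$\det\big(w_i(t_l)\big)=\prod_lw_1(t_l)\int_{t_1}^{t_2}\!\!\cdots\int_{t_{q-1}}^{t_q}\det\Big(\partial_t\frac{w_{i+1}}{w_1}(s_l)\Big)_{i,l<q}ds_{q-1}\cdots ds_1,$$
and the same identity holds for the $e_i$. By (5.6) and induction on $q$, $\det(e_i(t_l))$ has constant sign for small ordered $t_l$. Moreover, the quotient of the two determinants lies between positive constants, at all base points near $x_0$.

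Choose $t_1,\dots,t_q\in(0,2r]$ maximizing $|\det(e_i(t_l))|$. By Cramer's rule, each $w(\cdot,t)$ with $t\le2r$ is a combination of the $w(\cdot,t_l)$ with bounded coefficients. By (1.6) the same is true of the columns of $D(\cdot,r)$. Hence (1.4) gives
$$|W_{-t}f|\lesssim(t/r)^\delta\sum_l|W_{-t_l}f|,\qquad0<t\le r.\tag{6.2}$$

**The test function.** Assume the left side of (6.1). Let $V_1,V_2,\dots$ be the brackets of length at most $N$ of the $W_{-t_l}$, together with $\kappa\partial_1,\dots,\kappa\partial_n$. Here $\kappa>0$ is small, and in particular $|\langle\xi,V_i(x)\rangle|\le1$ for all $i$. Apply (5.4) with the parameters $(\alpha(t_1),\dots,\alpha(t_q))$. It shows that, for a suitable fixed $N$, $[V_i,V_j]=\sum c_{ij}^kV_k$ with uniformly smooth coefficients.

We use Street's uniform Frobenius theorem [18, §4], which states the following for spanning vector fields satisfying such relations. Number them so that $|\det(V_1,\dots,V_n)(x)|$ is maximal, and put
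$$\Theta(z)=\exp(z_1V_1+\dots+z_nV_n)\,x.$$
Then on some ball $\{|z|<\rho\}$ the map $\Theta$ is injective, $|\det\Theta'(z)|\approx|\det\Theta'(0)|$, and the pullbacks $\Theta^*V_i$ are bounded. The radius and the constants are uniform when the $V_i$ and $c_{ij}^k$ range over bounded subsets of $C^\infty$.

For $0<t\le\varepsilon$ let $\widetilde W_t=\Theta^*W_t$. Then $|\langle\xi,W_t(x)\rangle|\lesssim|\widetilde W_t(0)|$. We claim that, after decreasing $\rho$ uniformly,
$$|\{|z|<\rho:|\widetilde W_t(z)|<1\}|\lesssim\min\big(1,|\widetilde W_t(0)|^{-c}\big).\tag{6.3}$$
Indeed, $H=(\det\Theta')\widetilde W_t$ is analytic in $z$ and in the parameters $x,\kappa,\alpha(t_l),\alpha(t)$, for each of the finitely many possible numberings. By the Noetherian property and Krull's theorem, there is $m\ge1$ such that $H$ is a combination, with analytic coefficients, of its Taylor coefficients in $z$ of order at most $m$.

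Let $\Lambda\ge|H(0)|$ be the sum of the moduli of these Taylor coefficients. Then $\|H\|_{C^{m+1}}\lesssim\Lambda$. So some directional derivative, of order at most $m$, of some component of $H$ has modulus $\gtrsim\Lambda$ on a small fixed ball. The usual sublevel set estimate gives (6.3) with $c=1/m$.

Put $\mathcal B=\Theta(\{|z|<\rho\})\subset\Omega$. Let $f=F\circ\Theta^{-1}$, where $F\ge0$ is a fixed nonzero smooth function supported in $\{|z|<\rho\}$. Then $\|f\|^2\approx\|f\|_p\|f\|_{p'}\approx|\mathcal B|$. Define $m_\pm(t)=\langle f\circ\Gamma_{\pm t},f\rangle/\|f\|^2$. The boundedness of $\mathcal R$ gives
$$\Big|\int_0^\varepsilon(m_+-m_-)\,\frac{dt}t\Big|\lesssim1.\tag{6.4}$$
Clearly $m_-\ge0$ and $m_+\le1+Ct^\delta$. By (6.2), $m_-(t)\ge1-C(t/r)^\delta$ for $t\le r$. We shall prove that
$$\int_s^\varepsilon m_+(t)\,\frac{dt}t\lesssim1.\tag{6.5}$$
These bounds show that the integral in (6.4) is at most $C-\log(r/s)$, and (6.1) follows.

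**Proof of (6.5).** We have $m_+(t)\lesssim|\mathcal B|^{-1}|\{y\in\mathcal B:\Gamma_ty\in\mathcal B\}|$. Where it is defined, put $z_y(t)=\Theta^{-1}(\Gamma_ty)$, so that $t\dot z_y=\widetilde W_t(z_y)$.

The curves $z_y$ are bounded and belong to a single definable family. By o-minimality [8], each coordinate has boundedly many intervals of monotonicity, so their lengths are uniformly bounded. Hence the pairs $(y,t)$ with $|\widetilde W_t(z_y(t))|\ge1$ contribute $O(1)$ to (6.5).

By (6.3) and a change of variables, the other pairs contribute at most a constant times
$$\int_s^\varepsilon\min\big(1,|\langle\xi,W_t(x)\rangle|^{-c}\big)\,\frac{dt}t.$$
Now let $w,D$ belong to the positive half of the curve. For $s\le r'\le\varepsilon$ write $\langle\xi,W_t(x)\rangle=\langle\zeta,D(x,r')^{-1}w(x,t)\rangle$. This equals $1$ at $t=s$, so (1.4) forces $|\zeta|\gtrsim(r'/s)^\delta$. By (1.6) the integral over $[r',2r']$ is $O((s/r')^{c'})$ for some $c'>0$. Summing over $r'=2^ls$ proves (6.5), and completes the proof of Theorem C. ∎
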